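\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\title{On the dimension and topology of varieties of Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Varieties of Lie algebras, nilpotent Lie algebras, coclass, irreducible components, topology}
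\thanks{2020 Mathematics Subject Classification: Primary 17B30, Secondary 14F45}

\begin{document}

\begin{abstract}
We study the variety $\cL_n$ of all Lie brackets on $\C^n$ and its subvariety $\cN_n$ of nilpotent brackets. Neretin showed that their dimensions are $\frac2{27}n^3+O(n^{8/3})$. We find both dimensions exactly for all large $n$: if $a=\lfloor(2n+1)/3\rfloor$, then $\dim\cN_n=\frac12a(a+1)(n-a)$ and $\dim\cL_n=\dim\cN_n+a$. The variety $\cL_n$ has a unique component of maximal dimension, whose generic point is a two-step nilpotent algebra extended by a grading derivation. We list all components whose dimension is within $(\frac29-\varepsilon)n^2$ of the maximum, and compute the integral homology of the projectivized varieties in the corresponding degrees. We also show that the nilpotent algebras of coclass $r$ form a variety of dimension $\frac2{27}r^3+O(n^2\min\{\sqrt r,\,n^2/r^2\})$. The case $r=1$ is that of Lie algebras of maximal class.
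\end{abstract}

\maketitle

\section{Introduction}

The Lie algebra structures on a fixed vector space form an algebraic variety. Its geometry, and that of its nilpotent part, has been studied for more than fifty years; see, among others, \cite{V}, \cite{KN}, \cite{N}, \cite{Kh}, \cite{M}, \cite{BKT}.

Let $E=\C^n$. We write $\cL_n\subset\Hom(\Lambda^2E,E)$ for the variety of Lie brackets, $\cN_n$ for the subvariety of nilpotent brackets, and $\cN_{n,c}$ for the set of nilpotent brackets of class exactly $c$. The number $r=n-c$ is the {\it coclass}. The algebras of coclass one are the {\it filiform} algebras, or algebras of maximal class.

For filiform algebras, Barron, Kerner and Tvalavadze \cite{BKT} used the equations of \cite{M} to describe the components of the parameter spaces and their homology for $n=9,10,11$. For general $n$, as far as we know, even the dimensions of $\cL_n$ and $\cN_n$ were known only asymptotically: they are $\frac2{27}n^3+O(n^{8/3})$, by a theorem of Neretin \cite{N}.

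In Section \ref{topology} we show that for all large $n$
\[
\dim\cN_n=\frac{a(a+1)(n-a)}2,\qquad \dim\cL_n=\dim\cN_n+a,
\qquad\text{where } a=\Big\lfloor\frac{2n+1}3\Big\rfloor .
\]
We also find all the components of nearly maximal dimension, and the homology of the projectivized varieties in the top $(\frac49-o(1))n^2$ degrees. In Section \ref{algebra} we prove the structure theorem on which these results rest: the brackets outside one explicit family depend on about $\frac29n^2$ fewer parameters. We then estimate $\dim\cN_{n,c}$ for every $c$, from two-step algebras to filiform ones. The leading term turns out to be $\frac2{27}r^3$.

The constant $\frac2{27}$ comes from the enumeration of $p$-groups by Higman \cite{Hi} and Sims \cite{S}. We borrow from Sims the idea of first fixing a subalgebra with few generators, whose action then constrains the remaining brackets. Newman and Seeley lowered the error in Sims' exponent to $O(n^{5/2})$, see \cite[Ch.~5]{BNV}; for commutative algebras and for rings see \cite{P}, \cite{BM}. Our Lemma \ref{pair} plays the role of the estimates for bilinear maps in those works. What we add is a treatment of arbitrary Lie algebras by means of generic elements, a stability statement for the resulting bound, and a second count that is accurate enough to be exact.

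Two limitations should be noted. We have not computed how large $n$ must be, and the formulas fail for small $n$ (for instance, $\dim\cL_3=6$). Also, we make no claim about groups of order $p^n$.

The main results of the paper are Theorems \ref{top}, \ref{gap} and \ref{coclass}.

\section{Topology of the varieties $\cL_n$ and $\cN_n$}\label{topology}

All Lie algebras are over $\C$. We write $\g=(E,\mu)$ for the algebra with bracket $\mu$, and $\g^i$ for the terms of its lower central series. All constants implied by $O(\cdot)$ are absolute. The general facts about varieties that we use are collected in Appendix \ref{app}.

\subsection{General properties of standard brackets}

\begin{Definition}\label{standard}
Let $2\le a\le n-1$ and $w=n-a$. A skew-symmetric bracket on $E$ is {\bf standard of type $a$} if there are a subspace $W$ of dimension $w$ and a linear form $\psi$ vanishing on $W$ such that
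\begin{equation}\label{std}
[u,v]\equiv\psi(u)v-\psi(v)u\pmod W,\qquad [u,e]=2\psi(u)e
\end{equation}
for all $u,v\in E$ and $e\in W$.
\end{Definition}

For $\psi=0$ these are two-step nilpotent brackets. For $\psi\neq0$ the ideal $\ker\psi$ is two-step nilpotent, and an element $u$ with $\psi(u)=1$ acts on it with eigenvalues $1$ and $2$. That a semisimple derivation allows one to deform a nilpotent algebra in this way is known from \cite{GO}, \cite{HT}. Put
\[
f(n,a)=\tfrac12a(a+1)(n-a),\qquad d(n,a)=f(n,a)+a,
\]
\[
a_n=\lfloor(2n+1)/3\rfloor,\qquad f_n=f(n,a_n),\qquad d_n=d(n,a_n).
\]
Both $f_n$ and $d_n$ are $\frac2{27}n^3+\frac19n^2+O(n)$. We shall use the identity
\begin{equation}\label{cubic}
\tfrac2{27}r^3-\tfrac12t^2(r-t)=\tfrac12\big(t-\tfrac23r\big)^2\big(t+\tfrac13r\big).
\end{equation}

\begin{Proposition}\label{family}
Let $n\ge4$.

{\bf 1.} Standard brackets are Lie brackets. The pairs $(W,\mu)$ of type $a$ form a vector bundle $\cE_a$ over $\Gr(w,n)$, and $\dim\cE_a=d(n,a)$. The pairs with $\mu$ nilpotent are those with $\psi=0$. They form a subbundle $\cE_a^0$, and $\dim\cE_a^0=f(n,a)$.

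{\bf 2.} Call $(W,\mu)$ degenerate if $\psi=0$ and $\g^2\neq W$. Two non-degenerate pairs with the same $\mu$ coincide, whatever their types. If $\binom a2\ge w$, the degenerate pairs form a closed subset of $\cE_a^0$ of codimension $\binom a2-w+1$.

{\bf 3.} The function $d(n,a)$ attains its maximum only at $a=a_n$. The function $f(n,a)$ attains its maximum at $a=a_n$, and also at $a=a_n-1$ if $n\equiv1\pmod3$. If $d(n,a)\ge d_n-n^2$, then $a=\frac23n+O(\sqrt n)$.
\end{Proposition}

\begin{proof}
{\bf 1.} Fix $W$ and a complement $V$. The brackets satisfying \eqref{std} are given by
\[
[u,v]=\psi(u)v-\psi(v)u+\beta(u,v),\qquad [u,e]=2\psi(u)e,\qquad [W,W]=0,
\]
where $u,v\in V$, $e\in W$, and $\psi\in V^*$, $\beta\in\Hom(\Lambda^2V,W)$ are arbitrary. They form a linear space of dimension $a+\binom a2w$, while $\dim\Gr(w,n)=aw$.

For $u_1,u_2,u_3\in V$, the $V$-components in the Jacobi identity cancel, and the $W$-component is $2-1-1=0$ times the cyclic sum of $\psi(u_1)\beta(u_2,u_3)$. If one argument lies in $W$, the identity follows from $\psi([u,v])=0$. Finally, the eigenvalues of $\ad u$ are $0,\psi(u),2\psi(u)$, with multiplicities $1,a-1,w$. So $\mu$ is nilpotent exactly when $\psi=0$.

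{\bf 2.} If $\mu$ is nilpotent and the pair is non-degenerate, then $W=\g^2$. If $\mu$ is not nilpotent, some $\ad u$ has exactly two nonzero eigenvalues, $\lambda$ and $2\lambda$, and $W$ is the generalized eigenspace of $2\lambda$. The codimension in question is that of the non-surjective maps $\beta$.

{\bf 3.} Use $f(n,a+1)-f(n,a)=\frac12(a+1)(2n-3a-2)$. The last statement follows from \eqref{cubic} with $r=n$, $t=a$.
\end{proof}

Let $\cS_a\subset\cL_n$ and $\cS_a^0\subset\cN_n$ be the images of $\cE_a$ and $\cE_a^0$. They are irreducible, and they are closed because the Grassmannian is projective.

\subsection{The parameter spaces for large $n$}

As in \cite{BKT}, to discuss topology we remove the abelian bracket and projectivize. We denote the Gaussian binomial coefficient by $\binom na_T$.

\begin{Theorem}\label{top}
Let $0<\varepsilon<\frac29$, and let $n$ be sufficiently large in terms of $\varepsilon$.

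{\bf 1.} We have $\dim\cL_n=d_n$. The irreducible components of $\cL_n$ of dimension at least $d_n-(\frac29-\varepsilon)n^2$ are exactly the $\cS_a$ with $d(n,a)$ in this range, and they have dimension $d(n,a)$. In particular, $\cS_{a_n}$ is the only component of maximal dimension.

{\bf 2.} We have $\dim\cN_n=f_n$. The irreducible components of $\cN_n$ of dimension at least $f_n-(\frac29-\varepsilon)n^2$ are exactly the $\cS^0_a$ with $f(n,a)$ in this range, and they have dimension $f(n,a)$. There are two components of maximal dimension if $n\equiv1\pmod3$, and one otherwise.

{\bf 3.} Let $0\le j\le(\frac29-\varepsilon)n^2$ and $i=2(d_n-1-j)$. Then $H_{i-1}(\PP\cL_n,\Z)=0$, and $H_i(\PP\cL_n,\Z)$ is free, of rank equal to the coefficient of $T^j$ in
\[
\frac1{1-T}\sum_{a=2}^{n-1}T^{\,d_n-d(n,a)}\binom na_T .
\]
The same holds for $\PP\cN_n$, with $f_n$ and $f(n,a)$ in place of $d_n$ and $d(n,a)$.
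\end{Theorem}

\begin{proof}
Put $b=d_n-(\frac29-\frac\varepsilon2)n^2$. By Theorem \ref{gap} below, the non-standard Lie brackets form a set of dimension at most $b$. Let $A$ be the set of types $a$ with $d(n,a)\ge d_n-n^2$. For $a\in A$, Proposition \ref{family} shows that the degenerate pairs form a set of dimension at most $b$, and that $\dim\cS_a=d(n,a)$, $\dim\cS_a^0=f(n,a)$.

{\bf 1.} Every component of dimension greater than $b$ is one of the $\cS_a$. None of these is contained in another, since a standard bracket with $\psi\ne0$ has only one type.

{\bf 2.} The argument is the same, because $d_n-f_n=O(n)$. For $a\in A$, a generic bracket in $\cS_a^0$ has centre equal to $\g^2=W$. Any subspace satisfying \eqref{std} lies between $\g^2$ and the centre, so this bracket also has only one type.

{\bf 3.} Let $X=\PP\cL_n$, let $\tilde X$ be the disjoint union of the projective bundles $\PP\cE_a$, $a\in A$, and let $\pi:\tilde X\to X$ be the natural map. Let $\Delta\subset\tilde X$ be the degenerate locus. Define $B$ as the closure of $\pi(\Delta)\cup(X\setminus\pi(\tilde X))$, and put $\tilde B=\pi^{-1}(B)$. Then $\dim B\le b$. Since $\pi$ is injective outside $\Delta$, also $\dim\tilde B\le b$, and $\tilde X\setminus\tilde B\to X\setminus B$ is bijective. By \S\ref{pairs},
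\[
H_l(X,\Z)\cong\bigoplus_{a\in A}H_l(\PP\cE_a,\Z)\qquad\text{for } l\ge2b+2 ,
\]
and this covers the degrees in the statement. The groups on the right are given in \S\ref{bundles}. The rank of $\cE_a$ exceeds $n^2$ for $a\in A$, so the homology of the fibre may be replaced by the series $1/(1-T)$. The types $a\notin A$ do not contribute to the coefficient of $T^j$. For $\PP\cN_n$ use the bundles $\cE^0_a$.
\end{proof}

\begin{Remark}
For large $n$ the even Betti numbers of $\PP\cL_n$, read from the top degree, are $1,2,4,7,12,\ldots$ if $n\not\equiv1\pmod3$, and $1,3,6,11,19,\ldots$ if $n\equiv1\pmod3$.
\end{Remark}

\section{Structure of Lie algebras in families of large dimension}\label{algebra}

Two-step nilpotent algebras already depend on $\frac2{27}n^3+O(n^2)$ parameters, so the difficulty lies entirely in the upper bound. The error term in Neretin's bound is much larger than the differences between the dimensions of competing families, and that bound cannot tell which of them is the largest. Here are two such families.

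\begin{Example}\label{exgap}
Let $E=V\oplus Z\oplus\C e$ with $\dim V=a_n$. Take a surjection $\beta:\Lambda^2V\to Z$ and a nonzero $\chi\in V^*$. Put $[u,v]=\beta(u,v)$ and $[u,e]=\chi(u)e$ for $u,v\in V$, and let $Z$ be central. This Lie algebra is not nilpotent, and each $\ad u$ has at most one nonzero eigenvalue. Hence it is not standard. Its derived algebra is $Z\oplus\C e$, which can be any point of $\Gr(n-a_n,n)$. So these brackets form a set of dimension at least
\[
f_n-\binom{a_n}2=d_n-\tfrac29n^2+O(n).
\]
\end{Example}

\begin{Example}\label{exclass}
Let $2\le c\le n-1$ and $r=n-c$. Let $\mathrm m_0(c+1)$ be the filiform algebra with basis $e_1,\dots,e_{c+1}$ and nonzero brackets $[e_1,e_i]=e_{i+1}$, $2\le i\le c$. Its direct sum with a two-step nilpotent algebra of dimension $r-1$ has class $c$. Hence $\dim\cN_{n,c}\ge\frac2{27}r^3-O(r^2)$.
\end{Example}

We show that neither example can be essentially improved.

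\begin{Theorem}\label{gap}
The non-standard brackets form a subset of $\cL_n$ of dimension
\[
d_n-\tfrac29n^2+O(n^{7/4}).
\]
\end{Theorem}

\begin{Theorem}\label{coclass}
Let $2\le c\le n-1$ and $r=n-c$. Then
\[
\dim\cN_{n,c}=\tfrac2{27}r^3+O\big(n^2\min\{\sqrt r,\ n^2/r^2\}\big).
\]
\end{Theorem}

The error in Theorem \ref{coclass} is of order at most $n^2$ both when the coclass is bounded and when it is at least a fixed fraction of $n$. It is always $O(n^{12/5})$. We do not know whether it is $O(n^2)$ for all $r$.

The two proofs have a common first half, given in \S\S\ref{generic} and \ref{counting}. To treat both at once, we put $\cX_0=\cL_n$ and $\cX_c=\cN_{n,c}$ for $c\ge2$. We fix $c\in\{0,2,3,\dots,n-1\}$ and set
\[
r=n-c,\qquad m_0=2\lceil\sqrt{2r}\,\rceil+2 .
\]

\subsection{Subalgebras generated by generic elements}\label{generic}

We write $\langle x_1,\dots,x_m\rangle$ for the subalgebra generated by $x_1,\dots,x_m$. For a given algebra $\g$, let $h(m)$ be the largest dimension of such a subalgebra. It is attained for generic $x_1,\dots,x_m$.

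\begin{Lemma}\label{linear}
Let $\mu,\mu'\in\cL_n$, and suppose that $\ad_\mu x_i=\ad_{\mu'}x_i$ for $i=1,\dots,m$. Then the $x_i$ generate the same subalgebra $H$ for both brackets, and $\ad_\mu x=\ad_{\mu'}x$ for all $x\in H$. The difference $\delta=\mu-\mu'$ induces a homomorphism of $H$-modules $\Lambda^2(E/H)\to E$.
\end{Lemma}

\begin{proof}
Suppose the two adjoint operators agree for $x$ and for $y$. Then $\mu(x,y)=\mu'(x,y)$, and they agree for this element too, because $\ad[x,y]=[\ad x,\ad y]$. This proves the first two statements, and shows that $\delta(H,E)=0$. For $x\in H$, the operator $\ad x$ is a derivation of both brackets, hence of $\delta$.
\end{proof}

\begin{Lemma}\label{letters}
Let $M$ be a nilpotent Lie algebra of class $l\ge1$, and let $e=\dim M^2-(l-1)$. Then $M$ has a subalgebra of class $l$ with at most $\sqrt{2e}+2$ generators.
\end{Lemma}

\begin{proof}
It suffices to find a nonzero bracket of length $l$ with this many distinct entries in $G=\bigoplus G_i$, where $G_i=M^i/M^{i+1}$. Fix a basis of $G_1$ and call its elements letters. For a left-normed bracket of $l$ letters, let $\nu_p$ be the number of distinct letters among the first $p$. Choose a nonzero such bracket for which $(\nu_l,\nu_{l-1},\dots,\nu_1)$ is lexicographically smallest. Let $y_1,\dots,y_q$ be its letters, in order of first occurrence, and let $y_j$ first occur in position $p_j$. Then $p_j\ge j$. Put $A_j=\langle y_1,\dots,y_j\rangle$ and $A_0=0$.

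The initial bracket of length $p_j$ does not lie in $A_{j-1}$. Otherwise it would be a combination of left-normed brackets in $y_1,\dots,y_{j-1}$. Substituting one of them would give a nonzero bracket of length $l$ with a smaller $\nu_{p_j}$, and with no larger $\nu_p$ for $p>p_j$.

For $j\geq2$ this initial bracket is $[b,y_j]$ with $b\in A_{j-1}$. So it is a combination of elements
\[
\ad y_{i_{p_j-1}}\cdots\ad y_{i_1}(y_j),\qquad i_1,\dots,i_{p_j-1}<j .
\]
One of them lies outside $A_{j-1}$, and then so does each intermediate term $\ad y_{i_p}\cdots\ad y_{i_1}(y_j)$. Thus $A_j/A_{j-1}$ is nonzero in each of the degrees $1,\dots,p_j$. It follows that $\dim G_i\ge q-i+1$ for $2\le i\le q$, and
\[
e=\sum_{i=2}^l(\dim G_i-1)\ge\sum_{i=2}^q(q-i)=\binom{q-1}2 .\qedhere
\]
\end{proof}

\begin{Lemma}\label{pair}
Let $\mu\in\cX_c$ and $m\ge m_0$. For generic $x_1,\dots,x_m,y,y'$, the subalgebra $H=\langle x_1,\dots,x_m\rangle$ has dimension at least $c$, it has class $c$ if $c\neq0$, and
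\begin{equation}\label{cross}
[y,y']\in\langle H,y\rangle+\langle H,y'\rangle .
\end{equation}
\end{Lemma}

\begin{proof}
Put $p=\lceil\sqrt{2r}\,\rceil$. If $c\ne0$, then $\dim\g^2-(c-1)<r$. By Lemma \ref{letters}, some $p+2$ elements generate a subalgebra of class $c$, and therefore $p+2$ generic elements do. So in all cases $h(p+2)\ge c$, and it remains to prove \eqref{cross}.

This condition is constructible. If it does not hold generically, it fails generically. In that case take generic $z_1,\dots,z_{m+2}$, let $H_i$ be the subalgebra generated by all of them except $z_i$, and put $A=\langle z_1,\dots,z_{p+2}\rangle$. For $p+2<i<j\le m+2$, the space $H_i+H_j$ does not contain $[z_i,z_j]$. It does contain $A$ and every other bracket $[z_k,z_l]$, $k<l$. So these $\binom{m-p}2$ brackets are linearly independent modulo $A$. This is impossible, since $\binom{m-p}2\ge\binom{p+2}2>r\ge n-\dim A$.
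\end{proof}

\subsection{Counting brackets}\label{counting}

We bound dimensions by describing a bracket through a sequence of choices, as explained in \S\ref{fibres}. A choice ``costs $e$'' if, once the earlier choices are fixed, it ranges over a set of dimension at most $e$.

\begin{Proposition}\label{count}
Fix integers $m\ge m_0$ and $g,t,t',q\ge0$ with $q\le t$, and put $v=r-t$. The brackets in $\cX_c$ for which
\[
h(m)=n-t,\qquad h(m+1)=n-t+g,\qquad h(m+q)=n-t'
\]
form a set, if there are any, of dimension at most
\[
\big(qt+\tfrac12t'^{\,2}\big)v+O\big((m+g)n^2\big).
\]
\end{Proposition}

\begin{proof}
For such a bracket take generic $x_1,\dots,x_m,y_1,\dots,y_t$, and put
\[
H=\langle x_1,\dots,x_m\rangle,\qquad N_i=\langle H,y_i\rangle,\qquad K=\langle H,y_1,\dots,y_q\rangle .
\]
Then $\dim H=v+c$, the $y_i$ form a basis modulo $H$, $\dim N_i/H=g$, and $K$ has codimension $t'$. By Lemma \ref{pair}, $v\ge0$ and $[y_i,y_j]\in N_i+N_j$.

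First choose the vectors $x_i,y_j$ and the operators $\ad x_1,\dots,\ad x_m$. By Lemma \ref{linear}, this fixes $H$ and its action on $E$. Then choose the subspaces $N_i\supset H$, each at cost $gn$. So far the cost is $O((m+g)n^2)$.

We claim that each value $[y_i,y_j]$ now costs at most $v+4g$. If $c=0$, this holds because $\dim(N_i+N_j)\le v+2g$. Let $c\ne0$. The spaces $N_i/H$ are nilpotent $H$-modules of dimension $g$, and they span $E/H$. Hence any product of $g$ elements of $H$ annihilates $E/H$, and any product of $2g$ of them annihilates $\Lambda^2(E/H)$. Let $S\subset E$ be the subspace annihilated by all products of $2g$ elements of $H$. By Lemma \ref{linear}, two brackets with the same data have values at $(y_i,y_j)$ that differ by an element of $S\cap(N_i+N_j)$. Now $S\cap H$ is the term of index $2g$ of the upper central series of $H$. Since $H$ has class $c$, it has codimension at least $c-2g$ in $H$. Therefore
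\[
\dim\big(S\cap(N_i+N_j)\big)\le\dim(S\cap H)+2g\le v+4g ,
\]
as claimed.

Choose the values $[y_i,y_j]$ with $i\le q$; there are at most $qt$ of them. They determine $\ad y_1,\dots,\ad y_q$, and hence $K$ and its action on $E$. Some $t'$ of the $y_j$ form a basis modulo $K$, and their $\binom{t'}2$ brackets determine $\mu$. This gives the stated bound.
\end{proof}

For $\mu\in\cX_c$, let $s$ be the least integer $j\ge m_0$ with $h(j+1)\le h(j)+1$. Put
\[
\theta=n^2/r^{5/2},\qquad\text{so that}\qquad \theta r^3=n^2\sqrt r,\qquad\theta r\ge\sqrt r .
\]

\begin{Proposition}\label{stability}
{\bf 1.} We have $\dim\cX_c\le\frac2{27}r^3+O(n^2\sqrt r)$.

{\bf 2.} There are absolute constants $C$ and $\theta_0>0$ with the following property. If $\theta\le\theta_0$, then all $\mu\in\cX_c$ outside a set of dimension at most $\frac2{27}r^3-n^2\sqrt r$ satisfy
\begin{equation}\label{tame}
s\le C\theta r,\qquad\big|n-h(s)-\tfrac23r\big|\le C\sqrt\theta\,r .
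\end{equation}
\end{Proposition}

\begin{proof}
We attach an integer $m$ to each $\mu\in\cX_c$. If $s<2m_0$, take $m=s$. Otherwise take $m_0\le m<2m_0$ with $h(m+1)-h(m)\le r/m_0$; this is possible because $h(m_0)\ge c$. In both cases $m\le s$ and $m+g=O(\sqrt r)$, in the notation of Proposition \ref{count}. So the error term there is at most $C_0\theta r^3$, with $C_0\geq1$ absolute. There are finitely many possibilities for the function $h$, and we treat each separately.

{\bf 1.} Take $q=0$. By \eqref{cubic}, the dimension is at most
\begin{equation}\label{first}
\tfrac12t^2v+C_0\theta r^3\le\tfrac2{27}r^3-\tfrac16r\big(t-\tfrac23r\big)^2+C_0\theta r^3 .
\end{equation}

{\bf 2.} Put $C_1=\sqrt{6(C_0+1)}$ and $C_2=32(C_0+1)$. By \eqref{first}, we may discard the brackets with $|t-\frac23r|>C_1\sqrt\theta\,r$. If $\theta_0$ is small, the remaining ones have $t\ge r/2$ and $v\ge r/4$, and
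\[
q=\min\{s-m,\ \lceil C_2\theta r\rceil\}\le t/8 .
\]
Let $u=t-t'=h(m+q)-h(m)$. By the definition of $s$, we have $u\ge2q$. We claim that
\[
\tfrac12t^2-\big(qt+\tfrac12t'^{\,2}\big)=ut-\tfrac12u^2-qt\ge\tfrac14ut .
\]
For $u\le t/2$ this follows from $q\le u/2$. For $t/2<u\le t$ the left side is at least $\frac38t^2-\frac18t^2\ge\frac14ut$. Proposition \ref{count} now bounds the dimension by
\[
\tfrac2{27}r^3-\tfrac1{32}ur^2+C_0\theta r^3 .
\]
So we may also discard the brackets with $u\ge C_2\theta r$. For the rest, $q\le u/2<C_2\theta r$, which forces $q=s-m$. Thus $s=m+q=O(\theta r)$ and $n-h(s)=t-u$, and \eqref{tame} follows.
\end{proof}

We decrease $\theta_0$ so that $\theta\le\theta_0$ and \eqref{tame} imply $r\ge10$, $s\le r/10$ and $n-h(s)\ge\frac35r$.

\begin{Lemma}\label{structure}
Let $\theta\le\theta_0$, and let $\mu\in\cX_c$ satisfy \eqref{tame}. Then there are a linear form $\psi$ and an ideal $W\subset\ker\psi$ with the following properties.

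{\bf 1.} For all $u,v\in E$ we have $[u,v]\equiv\psi(u)v-\psi(v)u\pmod W$.

{\bf 2.} Generic elements $x_1,\dots,x_s$ generate $W\oplus\C x_1\oplus\dots\oplus\C x_s$. In particular, $W$ has codimension $a=\frac23r+O(\sqrt\theta\,r)$, and $a\ge\frac35r$.

{\bf 3.} If $c\ne0$, then $\psi=0$ and $W=\g^2$.
\end{Lemma}

\begin{proof}
Let $K=\langle x_1,\dots,x_s\rangle$ with the $x_i$ generic. Since $h(s+1)\le h(s)+1$, the space $K+\C y$ is a subalgebra for every $y$. By Lemma \ref{pair}, we have $y\wedge y'\wedge[y,y']=0$ in $\Lambda^3(E/K)$ for generic $y,y'$, hence for all $y,y'$. These two facts give
\[
[u,v]\in K+\C u+\C v\qquad\text{for all }u,v\in E .
\]
So $\ad u$ preserves every line in $E/(K+\C u)$, and acts on this space as a scalar $\psi(u)$. The function $\psi$ is linear. Indeed, given $u$ and $u'$, one can read off its values on $\C u+\C u'$ from the brackets with a single vector $v\notin K+\C u+\C u'$. By skew-symmetry,
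\begin{equation}\label{modK}
[u,v]\equiv\psi(u)v-\psi(v)u\pmod K
\end{equation}
when $u,v$ are independent modulo $K$, and therefore always. Using \eqref{modK} twice in the Jacobi identity, we get
\[
\psi([u_2,u_3])u_1+\psi([u_3,u_1])u_2+\psi([u_1,u_2])u_3\in K .
\]
As $\dim E/K\ge3$, this shows that $\psi(\g^2)=0$.

Let $W$ be the span of all the vectors $[u,v]-\psi(u)v+\psi(v)u$. Then $W\subset K\cap\ker\psi$, and {\bf 1} holds. It follows that $W$ is an ideal and that $K=W+\C x_1+\dots+\C x_s$.

We check that $\psi$, and so $W$, does not depend on the choice of the $x_i$. If $c\neq0$, then $\ad u$ is nilpotent and $\psi=0$, which also proves {\bf 3}. Let $c=0$, and suppose that $K$ and $K'$ give different forms $\psi$ and $\psi'$. By \eqref{modK}, $K+K'$ contains $\ker(\psi-\psi')$. This is impossible, since $K$ and $K'$ have dimension at most $\frac25n$.

Thus $W$ is a fixed subspace, of codimension at least $n-h(s)\ge s$. Generic $x_1,\dots,x_s$ are independent modulo $W$, and {\bf 2} follows.
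\end{proof}

\subsection{Proof of Theorem \ref{gap}}

The lower bound is Example \ref{exgap}. For the upper bound take $c=0$, so that $r=n$ and $\theta=n^{-1/2}$, and let $n$ be large. By Proposition \ref{stability}, the brackets that violate \eqref{tame} form a set of dimension less than $d_n-n^2$.

Let $\mu$ be a non-standard bracket satisfying \eqref{tame}. Take $\psi$, $W$ and generic $x_1,\dots,x_s$ as in Lemma \ref{structure}, and put $K=\langle x_1,\dots,x_s\rangle$, $w=\dim W=n-a$. Then
\[
s=O(\sqrt n),\qquad a=\tfrac23n+O(n^{3/4}).
\]
Let
\[
Z=\{e\in W:\ [x_i,e]=2\psi(x_i)e\ \text{ for }i=1,\dots,s\},\qquad k=\dim W/Z .
\]
Since $\mu$ is not standard and $x_1$ is generic, $k\ge1$. We fix the numbers $a,s,k$ and describe $\mu$ as follows.
\begin{enumerate}
\item Choose $W$, $\psi$, the vectors $x_i$, and $Z\subset W$. This costs at most $aw+(s+1)n+kw$.
\item Extend $x_1,\dots,x_s$ to a basis $x_1,\dots,x_a$ of a complement of $W$, and choose $[x_i,x_j]$ for $i\le s$, $i<j$. These values are known modulo $W$, so the cost is $\big(\binom a2-\binom{a-s}2\big)w$.
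\item Choose the maps $\ad x_i:W\to W$, $i\le s$. They are known on $Z$, so the cost is $skw$.
\end{enumerate}
The operators $\ad x_1,\dots,\ad x_s$ are now fixed. By Lemma \ref{linear}, two brackets with the same data differ by a homomorphism of $K$-modules $\delta:\Lambda^2(E/K)\to W$. The element $x_i$ acts on $E/K$ as the scalar $\psi(x_i)$, hence on $\Lambda^2(E/K)$ as $2\psi(x_i)$. So $\delta$ takes values in $Z$, and the rest of $\mu$ costs $\binom{a-s}2(w-k)$.

Since $aw+\binom a2w=f(n,a)$, the total is at most
\[
f(n,a)+(s+1)n-k\Big(\binom{a-s}2-(s+1)w\Big).
\]
The coefficient of $-k$ is $\frac29n^2+O(n^{7/4})$, while $k\ge1$ and $f(n,a)\le d_n$. This proves the theorem. \qed

\subsection{The case of a prescribed class}

We prove Theorem \ref{coclass}. The lower bound is Example \ref{exclass}. If $\theta>\theta_0$, then $\sqrt r=O(n^2/r^2)$, and the upper bound is part 1 of Proposition \ref{stability}. So let $\theta\le\theta_0$; we may decrease $\theta_0$ further. Then $n^2/r^2\le\sqrt r$, and by part 2 of the same proposition it suffices to show that the brackets satisfying \eqref{tame} form a set of dimension at most $\frac2{27}r^3+O(n^4/r^2)$.

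For such a bracket, take $W=\g^2$ and generic $x_1,\dots,x_s$ as in Lemma \ref{structure}. Put $K=\langle x_1,\dots,x_s\rangle$, and let $Z$ be the intersection of $W$ with the centre of $K$. Write $w=\dim W=n-a$ and $z=\dim Z$. By Lemma \ref{pair}, $K$ has class $c$. Hence $K/Z$ has class $c-1$, and its derived algebra, which lies in $W/Z$, has dimension at least $c-2$. Define $k\ge0$ by
\begin{equation}\label{excess}
\dim W/Z=c-2+k,\qquad\text{that is,}\qquad a+z=r+2-k .
\end{equation}

The count of the previous subsection would now let each $x_i$ act freely on all of $W/Z$, which is too expensive when $c$ is large. The next lemma avoids this.

\begin{Lemma}\label{core}
There is a subalgebra $H\subset K$, with at most $\sqrt{2k}+2$ generators, such that:

{\bf 1.} the space $W_0=Z+H^2$ has codimension at most $k$ in $W$;

{\bf 2.} all homomorphisms of $H$-modules $\Lambda^2(E/H)\to W$ take values in one subspace $S\subset W$ of dimension at most $z+3k+4$.
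\end{Lemma}

\begin{proof}
Apply Lemma \ref{letters} to $K/Z$, and lift the generators to $K$. They generate a subalgebra $H$ whose image in $K/Z$ has class $c-1$. So the image of $H^2$ in $W/Z$ has dimension at least $c-2$, which gives {\bf 1}.

The algebra $H$ maps $E$ into $W$, acts nilpotently on $W/W_0$, and maps $W_0$ into $H$. Hence any product of $k+2$ elements of $H$ annihilates $E/H$, and any product of $2k+4$ of them annihilates $\Lambda^2(E/H)$. Let $S$ be the subspace of $W$ annihilated by all products of $2k+4$ elements of $H$. Then $S\cap H$ lies in the term of index $2k+4$ of the upper central series of $H$. Since $H$ has class at least $c-1$, the image of $H^2$ in $W/S$ has dimension at least $c-2k-6$. By \eqref{excess},
\[
\dim S\le w-c+2k+6=z+3k+4 .\qedhere
\]
\end{proof}

We fix the numerical invariants and describe $\mu$ as follows.
\begin{enumerate}
\item Choose $W$, $Z$, the vectors $x_i$, the generators of $H$, and the adjoint operators of these generators. This costs $O\big(n^2(1+\sqrt k)\big)$, and fixes $H$, $W_0$ and $S$. By Lemmas \ref{linear} and \ref{core}, every further value of $\mu$ costs at most $z+3k+4$.
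\item Choose $\ad x_1,\dots,\ad x_s$. These operators vanish on $Z$ and are known on $H$. So it suffices to choose at most $sk$ values on a complement of $W_0$ in $W$, and $\binom a2-\binom{a-s}2$ values on a complement of $W$ that contains the $x_i$.
\item By Lemma \ref{linear}, $\mu$ is now determined up to a homomorphism of $K$-modules $\Lambda^2(E/K)\to W$. Since $K$ acts trivially on $E/K$, such a map takes values in $Z$. This last choice costs $\binom{a-s}2z$.
\end{enumerate}
The numbers $a,z,k$ are at most $r+2$, so the total is at most
\[
\tfrac12a^2z+O\big(sr(k+1)\big)+O\big(n^2(1+\sqrt k)\big).
\]
By \eqref{excess}, \eqref{cubic} and the inequality $a\ge r/2$,
\[
\tfrac12a^2z=\tfrac12a^2(r+2-a)-\tfrac12a^2k\le\tfrac2{27}(r+2)^3-\tfrac18r^2k .
\]
As $s\le C\theta_0r$, for small $\theta_0$ the term $O(sr(k+1))$ is at most $\frac1{16}r^2(k+1)$. The total is therefore at most
\[
\tfrac2{27}r^3+O\big(n^2(1+\sqrt k)\big)-\tfrac1{16}r^2k .
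\]
Maximizing over $k\ge0$, we obtain $\frac2{27}r^3+O(n^4/r^2)$. This completes the proof of Theorem \ref{coclass}. \qed

\appendix

\section{}\label{app}

For the reader's convenience we state the standard facts on dimension and homology that are used in Sections \ref{topology} and \ref{algebra}.

\subsection{Constructible sets and dimension}\label{fibres}

By Chevalley's theorem, a set defined by polynomial equations, inequations and quantifiers is constructible. This applies to all the sets of brackets, vectors and subspaces considered above. A constructible subset of an irreducible variety either contains a dense open set or is disjoint from one. In the first case its defining property is said to hold {\it generically}.

Let $Y$ be a constructible set, and let $p_1,\dots,p_l$ be morphisms from $Y$ to varieties. Suppose that for each $i$, on every fibre of $(p_1,\dots,p_{i-1})$, the map $p_i$ takes its values in a set of dimension at most $e_i$. Then $\dim p_l(Y)\le e_1+\dots+e_l$. This follows by induction from the theorem on the dimension of fibres; see \cite[Ex.~II.3.19, II.3.22]{Ha}. We apply it with $Y$ a set of brackets equipped with auxiliary vectors and subspaces, and with $p_l$ the bracket itself.

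\subsection{Homology of a pair}\label{pairs}

Let $\pi:\tilde X\to X$ be a morphism of complex projective varieties, let $B\subset X$ be closed, and put $\tilde B=\pi^{-1}(B)$. Suppose that $\tilde X\setminus\tilde B\to X\setminus B$ is bijective. Then $\tilde X/\tilde B\to X/B$ is a continuous bijection of compact Hausdorff spaces. Both pairs can be triangulated \cite{Hir}, so $H_l(\tilde X,\tilde B;\Z)\cong H_l(X,B;\Z)$ for all $l$. If $B$ and $\tilde B$ have complex dimension at most $b$, the exact sequences of the two pairs give $H_l(\tilde X,\Z)\cong H_l(X,\Z)$ for $l\ge2b+2$.

\subsection{Projective bundles over Grassmannians}\label{bundles}

Let $\cE$ be a vector bundle of rank $\rho$ over $\Gr(n-a,n)$. The Schubert cells and the Leray--Hirsch theorem \cite[\S4.D]{Hat} show that the integral homology of $\PP\cE$ is free and vanishes in odd degrees, and that
\[
\sum_j\operatorname{rank}H_{2j}(\PP\cE,\Z)\,T^j=\binom na_T\,(1+T+\dots+T^{\rho-1}).
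\]
This polynomial is palindromic, so it also gives the Betti numbers counted from the top degree.

\begin{thebibliography}{BNV}

\bibitem[BKT]{BKT} T. Barron, D. Kerner, M. Tvalavadze, {\it On varieties of Lie algebras of maximal class}, Canad. J. Math. 67 (2015), 55--89; arXiv:1403.5793.

\bibitem[BM]{BM} S. R. Blackburn, K. R. McLean, {\it The enumeration of finite rings}, J. London Math. Soc. (2) 106 (2022), 3240--3262.

\bibitem[BNV]{BNV} S. R. Blackburn, P. M. Neumann, G. Venkataraman, {\it Enumeration of finite groups}, Cambridge Tracts in Mathematics 173, Cambridge University Press, 2007.

\bibitem[GO]{GO} F. Grunewald, J. O'Halloran, {\it Deformations of Lie algebras}, J. Algebra 162 (1993), 210--224.

\bibitem[Ha]{Ha} R. Hartshorne, {\it Algebraic geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem[Hat]{Hat} A. Hatcher, {\it Algebraic topology}, Cambridge University Press, 2002.

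\bibitem[HT]{HT} J. F. Herrera-Granada, P. Tirao, {\it The Grunewald--O'Halloran conjecture for nilpotent Lie algebras of rank $\ge1$}, Comm. Algebra 44 (2016), 2180--2192.

\bibitem[Hi]{Hi} G. Higman, {\it Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. (3) 10 (1960), 24--30.

\bibitem[Hir]{Hir} H. Hironaka, {\it Triangulations of algebraic sets}, Proc. Sympos. Pure Math. 29, Amer. Math. Soc., 1975, 165--185.

\bibitem[Kh]{Kh} Yu. B. Khakimdjanov, {\it Vari\'et\'e des lois d'alg\`ebres de Lie nilpotentes}, Geom. Dedicata 40 (1991), 269--295.

\bibitem[KN]{KN} A. A. Kirillov, Yu. A. Neretin, {\it The variety $A_n$ of $n$-dimensional Lie algebra structures}, Amer. Math. Soc. Transl. (2) 137 (1987), 21--30.

\bibitem[M]{M} D. V. Millionshchikov, {\it The variety of Lie algebras of maximal class}, Proc. Steklov Inst. Math. 266 (2009), 177--194; arXiv:0904.3181.

\bibitem[N]{N} Yu. A. Neretin, {\it An estimate of the number of parameters defining an $n$-dimensional algebra}, Math. USSR-Izv. 30 (1988), 283--294.

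\bibitem[P]{P} B. Poonen, {\it The moduli space of commutative algebras of finite rank}, J. Eur. Math. Soc. 10 (2008), 817--836.

\bibitem[S]{S} C. C. Sims, {\it Enumerating $p$-groups}, Proc. London Math. Soc. (3) 15 (1965), 151--166.

\bibitem[V]{V} M. Vergne, {\it Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes}, Bull. Soc. Math. France 98 (1970), 81--116.

\end{thebibliography}

\end{document}
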